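\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bw}{\mathbf{w}}
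\newcommand{\Qpbar}{\overline{\bQ}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[Adjoint Selmer groups at every critical point]{Adjoint Selmer groups of automorphic Galois representations at every critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be the $p$-adic Galois representation of a regular algebraic, conjugate self-dual cuspidal representation of $\GL_n$ over a CM field, and suppose that $\rho$ is irreducible over the cyclotomic tower. We prove that the Bloch--Kato Selmer group of every critical Tate twist of $\ad\rho$ vanishes. There is no condition on $p$, on the residual representation, or on the weight, and the extreme critical points are included.
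\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\textbf{Context.} Let $F$ be a CM field, $F^+$ its totally real subfield, and $\delta$ the quadratic character of $F/F^+$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\bA_F)$ of unitary type, meaning that $\pi^c\cong\pi^\vee$. An isomorphism $\iota:\Qpbar\to\bC$ gives a representation $r_{\pi,\iota}:G_F\to\GL_n(\Qpbar)$, and conjugate self-duality extends $\ad r_{\pi,\iota}$ to $G_{F^+}$. Newton and Thorne \cite[Theorem A]{NT} proved that $H^1_f(F^+,\ad r_{\pi,\iota})=0$ if $r_{\pi,\iota}(G_{F(\zeta_{p^\infty})})$ is enormous. Thorne \cite{Tho} replaced `enormous' by `irreducible'.

These theorems confirm the Bloch--Kato prediction for the adjoint $L$-function at $s=0$ and $s=1$. This $L$-function usually has other critical points. Let $\epsilon$ be the cyclotomic character, let $\eta$ be a character of $G_{F^+}$ of finite order, and consider
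\[ W=\ad r_{\pi,\iota}\otimes\eta\epsilon^j,\qquad j\in\{-k,\,k+1\},\quad k\geq 0. \]
Let $g(\pi)$ be the least difference between two Hodge--Tate weights of $r_{\pi,\iota}$ at the same embedding of $F$ (with $g(\pi)=\infty$ if $n=1$). Then $W$ is critical exactly when
\begin{equation}\label{eq:crit}\tag{$\ast$}
k<g(\pi)\quad\text{and}\quad \eta(c_v)=(-1)^k\ \text{ for all }v\mid\infty .
\end{equation}
The conjectures of Bloch and Kato \cite{BK} predict that $H^1_f(F^+,W)=0$ in all of these cases.

\textbf{Our results.} We prove this prediction in the whole critical range.

\begin{introthm}\label{thmA}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\bA_F)$ of unitary type, let $p$ be a prime, and let $W=\ad r_{\pi,\iota}\otimes\eta\epsilon^j$ be critical. Suppose that the restriction of $r_{\pi,\iota}$ to $G_{F(\zeta_{p^\infty})}\cap\ker\eta$ is irreducible. Then $H^1_f(F^+,W)=0$.
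\end{introthm}

When $\eta=\delta^k$ the hypothesis is that of \cite{Tho}, and so is weaker than that of \cite{NT}. It holds for every $\eta$ if some local component of $\pi$ is a twist of the Steinberg representation (see \cite[\S 2.5]{NT}). The case $k=0$ is Thorne's theorem, which we quote. The work of this paper concerns $k\geq1$.

For $n=1$ the theorem is a case of Soul\'e's results on the cohomology of rings of integers \cite{Sou}. For symmetric squares of ordinary modular forms, twisted by suitable Dirichlet characters, Loeffler and Zerbes \cite{LZ} bound Selmer groups using an Euler system. A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} have extended \cite{NT} in another direction: they keep $j=0$ and remove self-duality, assuming enormous image and purity.

For Hilbert modular forms we obtain the following statement, which has no hypothesis on the prime $p$.

\begin{introthm}\label{thmB}
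Let $F$ be totally real, and let $r:G_F\to\GL_2(\Qpbar)$ be attached to a non-CM regular algebraic Hilbert cusp form whose least weight is $\kappa_0$. Let $b\geq1$ and $0\leq k\leq\kappa_0-2$. Let $\vartheta$ be an Artin representation of $G_F$ in which every complex conjugation acts by $(-1)^{b+k+1}$. Then for $j\in\{-k,k+1\}$,
\[ H^1_f\bigl(F,\Sym^{2b}r\otimes(\det r)^{-b}\otimes\vartheta\otimes\epsilon^j\bigr)=0 . \]
\end{introthm}

One expects that the irreducibility hypothesis in Theorem \ref{thmA} is unnecessary, and that the Selmer group also vanishes for all non-critical twists with $j\leq0$. We prove neither of these.

The proof does not use deformation rings. It has three ingredients. The first is a geometric source of Galois cohomology classes. The Speh representation of length $k+1$ built from $\pi$ is cohomological precisely when $k<g(\pi)$. Its contribution to the cohomology of a unitary Shimura variety contains a Galois representation $P$ and, $2k$ degrees higher, the twist $P(-k)$. We let a derived Hecke operator of degree $2k+1$, in the sense of Venkatesh \cite{Ven}, act on the \'etale cohomology complex. For reasons of weight it is almost zero on cohomology, so it defines an extension of $P$ by $P(-k)$ modulo $p^M$. We show that the ramification of this extension is given by a partial Frobenius operator. Global reciprocity then constrains the Selmer group, as in Flach's argument \cite{Fla}.

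The second ingredient is a proof that these torsion extensions are semistable at $p$. Here we use the `basic lemma' of Beilinson and Nori \cite{Nor}, in the spirit of Emerton and Gee \cite{EG}.

The third ingredient is needed to reach every critical point. When $n$ is even and, for example, consecutive Hodge--Tate weights always differ by $k+1$, we meet the parity obstruction that is familiar from Hilbert modular forms of parallel weight $2$. As in Caraiani's work \cite{Car12}, we therefore use a group which is indefinite at two places. Then $P$ has dimension $n^2$, and we must know that the partial Frobenius operators at \emph{different} primes respect a single tensor decomposition of $P$. This is predicted by the plectic conjectures of Nekov\'a\v{r} and Scholl \cite{NS}, but it cannot be read off from the Galois action, because the two tensor factors may be isomorphic. We prove the version that we need (Theorem \ref{thm:plectic}). For forms with very large monodromy it follows from the congruence relation, by an argument close to that of \cite{Nek}. We deduce the general case from the $p$-adic continuity of traces as the weight and the tame character vary.

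We use one case of Arthur's multiplicity formula, which rests on Mok's classification \cite{Mok}. That classification has been made unconditional in \cite{AGI} and \cite{HD}.

\textbf{Organization of this paper.} Section \ref{sec:ss} contains the $p$-adic Hodge theory. In Section \ref{sec:derived} we construct the extensions and prove a reciprocity law. In Section \ref{sec:partial} we identify the partial Frobenius operators. Theorems \ref{thmA} and \ref{thmB} are deduced in Section \ref{sec:app}.

\section{Notation and preliminaries}\label{sec:not}

We fix a complex conjugation $c\in G_{F^+}$, write $\gamma^c=c\gamma c$, and put $\Gamma_\infty=G_{F(\zeta_{p^\infty})}$. If $w$ is a finite place of $\overline F$, then $\Frob_w$ is a geometric Frobenius element, and $w$ also denotes the induced place of $F$. The character $\epsilon$ has Hodge--Tate weight $-1$. We let $E\subset\Qpbar$ be a finite extension of $\bQ_p$, enlarged whenever necessary, and $\cO$ its ring of integers. A trace on a graded space is an alternating trace.

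Let $\pi$ be as in Theorem \ref{thmA}, and let $r=r_{\pi,\iota}$. Then $r$ is de Rham with distinct Hodge--Tate weights, and its Weil--Deligne representation at every finite place is pure (see \cite[Theorem 2.1.1]{BLGGT}, \cite{Car12}, \cite{Car14}). There is a perfect symmetric pairing on $E^n$, with adjoint $X\mapsto X^*$, such that
\begin{equation}\label{eq:pol}
r(\gamma^c)^{-1}=\epsilon^{n-1}(\gamma)\,r(\gamma)^*\qquad(\gamma\in G_F),
\end{equation}
and $c$ acts on $\ad r$ by $X\mapsto -X^*$.

\begin{lemma}\label{lem:local}
Let $k\geq0$, and let $v$ be a finite place of $F$. Then $H^1_f(F_v,\ad r(k+1))$ is zero if $v\nmid p$, and equals $H^1_e(F_v,\ad r(k+1))$ if $v\mid p$.
\end{lemma}

\begin{proof}
By purity, Frobenius has only negative weights on the kernel of the monodromy operator of $\ad r(k+1)$. So $H^0(F_v,\ad r(k+1))=0$ if $v\nmid p$, and $1-\varphi$ is bijective on $D_{\mathrm{cris}}$ if $v\mid p$.
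\end{proof}

We call $W=\ad r\otimes\eta\epsilon^j$ \emph{critical} if
\[ \sum_{v\mid p}\dim D_{\mathrm{dR}}(W|_{G_{F^+_v}})/\mathrm{Fil}^0=\sum_{v\mid\infty}\dim W^{c_v}. \]

\begin{lemma}\label{lem:crit}
The representation $W$ is critical if and only if \eqref{eq:crit} holds. In this case
\[ h^1_f(F^+,W)-h^0(F^+,W)=h^1_f(F^+,W^\vee(1))-h^0(F^+,W^\vee(1)). \]
\end{lemma}

\begin{proof}
The definition is symmetric in $W$ and $W^\vee(1)$, so let $j=-k$. The left side counts the pairs of Hodge--Tate weights which differ by more than $k$. It is at most $[F^+:\bQ]\,n(n-1)/2$, with equality if and only if $k<g(\pi)$. The dimension of $W^{c_v}$ is $n(n-1)/2$ if $\eta(c_v)=(-1)^k$, and $n(n+1)/2$ otherwise. This proves the first assertion. The second is the Greenberg--Wiles formula.
\end{proof}

\section{Correspondences and semistable representations}\label{sec:ss}

Let $K/\bQ_p$ be finite. Let $\cS^{[a,b]}$ be the category of finite $\cO[G_K]$-modules which are subquotients of lattices in semistable representations with Hodge--Tate weights in $[a,b]$. It is closed under subquotients and finite direct sums.

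Let $\cX$ be a projective, strictly semistable $\cO_K$-scheme of relative dimension $h$, with generic fibre $X$ and geometric generic fibre $\overline X$. Let $\cV$ be a lisse sheaf of free $\cO$-modules on $X$. We assume that $\cV[1/p]$ is a direct summand of a Tate twist of a relative cohomology sheaf of a projective abelian scheme over $\cX$. Put $\cV_M=\cV/p^M$.

Suppose given finite \'etale maps $f_1,f_2:\cY\to\cX$, an isomorphism $f_2^*\cV\cong f_1^*\cV$, an \'etale torsor over $\cY$ under a finite group $\Delta$, and a class $\omega\in H^t(\Delta,\bZ/p^M)$. They define a morphism
\[ \Theta=f_{1,*}\circ\omega\circ f_2^*:R\Gamma(\overline X,\cV_M)\to R\Gamma(\overline X,\cV_M)[t] \]
in the derived category of $\cO/p^M[G_K]$-modules.

\begin{prop}\label{prop:ss}
There is an interval $[a,b]$, depending only on $\cX$ and $\cV$, such that the cohomology groups of the cone of $\Theta$ lie in $\cS^{[a,b]}$.
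\end{prop}

\begin{proof}
We may replace $K$ by a finite unramified extension, since a module embeds in the induction of its restriction. Let $\cZ$ be $\cX$ or $\cY$. A \emph{frame} on $\cZ$ is a pair $(A,B)$ of disjoint finite sets of relatively ample divisors, each with more than $h$ elements, which together with the special fibre form a strict normal crossings divisor. For non-empty $I\subset A$ and $J\subset B$, let $D_I,D_J\subset\overline Z$ be the corresponding unions. If $\cF$ is a locally constant sheaf of finite $\cO$-modules on $Z$, consider
\[ H^i(\overline Z-D_J,\,D_I-D_J;\,\cF). \]
This group vanishes for $i>h$, because $\overline Z-D_J$ is affine. It is dual to the group of degree $2h-i$ obtained by exchanging $I$ and $J$ and replacing $\cF$ by $\cF^\vee(h)$, so it also vanishes for $i<h$. The remaining group $H_{I,J}(\cF)$ is therefore an exact functor of $\cF$.

Resolve $\cF$ on the left by its extensions by zero from the open sets $Z-D_I$, and take \v{C}ech complexes for the covering by the complements of the members of $B$. Filter the result by $|J|-|I|$. Each graded piece has cohomology in one degree. So $R\Gamma(\overline Z,\cF)$ is represented, functorially in $\cF$, by a complex $C_{A,B}(\cF)$ having $H_{I,J}(\cF)$ in degree $h+|J|-|I|$. If $(A',B')$ is a frame containing $(A,B)$, there are quasi-isomorphisms
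\begin{equation}\label{eq:frames}
C_{A,B}(\cF)\to C_{A',B}(\cF)\leftarrow C_{A',B'}(\cF),
\end{equation}
compatible with the identifications with $R\Gamma(\overline Z,\cF)$.

Suppose that $\cF$ is a quotient of a sum of copies of $f_*f^*\cV$, where $f:\cZ'\to\cZ$ is finite \'etale. By exactness, $H_{I,J}(\cF)$ is a quotient of a sum of copies of $\varprojlim_M H_{I,J}(f_*f^*\cV_M)$, and this limit is torsion-free. After inverting $p$, it is a direct summand of a twist of the cohomology of the analogous pair in the abelian scheme over $Z'$. That cohomology is de Rham \cite{Bei}, with weights bounded in terms of the dimension. It is a successive extension of subquotients of twists of the cohomology of intersections of the divisors. These are semistable \cite{Tsu}, so it is semistable \cite{Ber}. Thus $H_{I,J}(\cF)\in\cS^{[a,b]}$ for an interval depending only on $\cX$ and $\cV$.

Now choose two frames on $\cX$ whose pullbacks, by $f_1$ and $f_2$ respectively, together form a frame on $\cY$. This can be done one divisor at a time, after an unramified extension. Indeed, the restriction of $f_i$ to each stratum of the special fibre is unramified, so Bertini's theorem applies to it. The maps $f_2^*$ and $f_{1,*}$ are then maps between the complexes $C_{A,B}$. The class $\omega$ is represented by a roof of bounded complexes of finite $\bZ/p^M[\Delta]$-modules, and we can tensor this roof with $\cV$ and apply $C_{A,B}$. Using \eqref{eq:frames}, we see that $\Theta$ comes from the bounded derived category of $\cS^{[a,b]}$. So does its cone.
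\end{proof}

\begin{lemma}\label{lem:limit}
Let $T_1,T_2$ be lattices in semistable representations of $G_K$. Let $\xi\in H^1(K,\Hom(T_2,T_1)(1))$ have image in $H^1_e$. Suppose that $M_j\to\infty$, and that $\kappa_j\in H^1(K,\Hom(T_1,T_2)/p^{M_j})$ is the class of an extension lying in a fixed category $\cS^{[a,b]}$. Then $\inv(\kappa_j\cup\xi)\to0$.
\end{lemma}

\begin{proof}
The cohomology groups with finite coefficients are finite, so we may assume that $\kappa_j$ converges to a class $\kappa\in H^1(K,\Hom(T_1,T_2))$. Every finite quotient of the extension $\kappa$ lies in $\cS^{[a,b]}$. By the main theorem of \cite{Liu}, the extension is semistable. So $\kappa$ lies in $H^1_g$, which is orthogonal to $H^1_e$ \cite[Proposition 3.8]{BK}.
\end{proof}

\section{Derived Hecke operators}\label{sec:derived}

\subsection{Set-up}\label{sec:setup}
In this section and the next we fix the following data.
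\begin{itemize}
\item A CM field $F\subset\bC$ containing an imaginary quadratic field $F_0$ in which $p$ splits. We assume that $F/F^+$ is unramified at all finite places, and that $[F^+:\bQ]$ is even and at least $4$.
\item An involution $\varsigma$ of $F$ over $F_0$ which fixes no $p$-adic place.
\item An integer $N\geq2$ and the unitary group $G$ over $F^+$ of a Hermitian space of dimension $N$. The signature is $(1,N-1)$ at the embeddings $1$ and $\varsigma$, and $(0,N)$ at the other embeddings over $F_0$. We take $G$ quasi-split at all finite places, which is possible because $[F^+:\bQ]$ is even.
\end{itemize}
Let $Z=\Res_{F_0/\bQ}\mathbf G_m$, and fix a neat open compact subgroup of $Z(\bA^\infty)$ which is maximal at $p$. A \emph{level} is a neat open compact subgroup $U=\prod_vU_v$ of $G(\bA_{F^+}^\infty)$ which is Iwahori above $p$ and hyperspecial at the inert places.

Let $X=X_U$ be the Shimura variety over $F$ of $Z\times\Res_{F^+/\bQ}G$. It is smooth and projective. As in \cite{RSZ}, it is open and closed in a moduli scheme of pairs $(A_0,A)$ with level structure. Here $A_0$ is an elliptic curve with an action of $\cO_{F_0}$, and $A$ is a polarized abelian scheme of dimension $N[F^+:\bQ]$ with an action of $\cO_F$. We fix signs as follows. The field $F_0$ acts on $\Lie A_0$ through the conjugate of the structure map. The part of $\Lie A$ on which $F_0$ acts through the structure map is a sum of two line bundles, on which $F$ acts through $1$ and $\varsigma$. We call their Chern classes $L_1,L_2\in H^2(X,\bZ_p(1))$.

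A dominant weight $\lambda=(\lambda_\tau)_\tau$ of $\Res_{F^+/\bQ}G$ gives a lisse sheaf $\cV=\cV_\lambda$ of free $\cO$-modules on $X$. After inverting $p$, it is a direct summand of a twist of the relative cohomology of a power of $A_0\times A$, and $H^i(\overline X,\cV)[1/p]$ is pure of weight $i$.

Let $\Sigma$ be a finite set of primes containing $p$ and all primes at which $F$, the level or the moduli datum is ramified. Away from $\Sigma$, the moduli problem gives a smooth projective model of $X$. Suppose that $x$ is a place of $F$ above a prime $q\notin\Sigma$ which splits in $F_0$, and that $y$ lies above the same place of $F_0$ as $x$. On the special fibre at $x$, the dimension of $A[y^\infty]$ is the number of times $y$ occurs in the list $x,x^\varsigma$.

At a $p$-adic place, the moduli problem gives a projective model which is \'etale locally a product of two strictly semistable schemes \cite[\S2]{Car12}. Blowing up the standard divisors in its special fibre, in a fixed order, makes it strictly semistable \cite{Har}. Hecke correspondences away from $p$ are finite \'etale and preserve these divisors. They therefore extend to finite \'etale correspondences on the blow-up, and Proposition \ref{prop:ss} applies to them.

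\subsection{Partial Frobenius}
We call a place $w$ of $\overline F$ \emph{suitable} if its residue characteristic $q$ is not in $\Sigma$ and $F_w=\bQ_q$. Then the places $w,w^c,w^\varsigma,w^{\varsigma c}$ of $F$ are distinct. Let $u$ be the place of $F_0$ below $w$.

Let $Y=Y_w$ classify points $(A_0,A)$ of $X$ together with a subgroup $\cG\subset A[w]$ of order $q$. There is a quasi-isogeny $A\to A'$, preserving polarizations, which is the quotient by $\cG$ on $A[w^\infty]$ and an isomorphism away from $w$ and $w^c$. Let $f_1,f_2:Y\to X$ be given by $(A_0,A)$ and $(A_0,A')$. The quasi-isogeny identifies $f_2^*\cV$ with $f_1^*\cV$. We define an $\bF_q^\times$-torsor over $Y$ by
\[ Y_1=\mathrm{Isom}(A_0[u],\cG). \]
The Cartier dual of $\cG$ is a subgroup of $A'[w^c]$. This gives an isomorphism
\begin{equation}\label{eq:transpose}
Y_w\cong Y_{w^c},\ \text{ which exchanges $f_1$ and $f_2$ and inverts the torsor $Y_1$.}
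\end{equation}
Subgroups of $A[w]$ of order $q^i$ define Hecke operators $T_{w,i}$ in the same way. We put
\[ Q_w(X)=\sum_{i=0}^N(-1)^iq^{i(i-1)/2}T_{w,i}X^{N-i}. \]

On the special fibre of $X$ at $w$, the kernel of Frobenius on $A[w]$ has order $q$. Taking it for $\cG$ gives an endomorphism $\Phi_w:(A_0,A)\mapsto(A_0,A')$ of the special fibre. Using $A[w^\varsigma]$ gives another endomorphism $\Phi'_w$. They are defined on the whole tower of levels prime to $q$. They commute with each other and with Hecke operators away from $q$. We use the same symbols for the operators which they induce on the cohomology of $\overline X$, by pullback and specialization at $w$. We have $\Phi_wL_1=qL_1$ and $\Phi'_wL_2=qL_2$.

\begin{lemma}\label{lem:ES}
The maps $\Phi_w$ and $\Phi'_w$ are universal homeomorphisms. On the $Z(\bA^\infty)$-invariants of $H^*(\overline X,\cV)[1/p]$ we have
\[ \Frob_w=\Phi_w\Phi'_w,\qquad Q_w(\Phi_w)=0,\qquad Q_{w^\varsigma}(\Phi'_w)=0 . \]
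\end{lemma}

\begin{proof}
Comparing kernels shows that the Frobenius of the special fibre is the composite of $\Phi_w\Phi_w'$ with $(A_0,A)\mapsto(A_0/A_0[u^c],A/A[u^c])$. The latter is the action of an element of $Z(\bQ_q)$. This proves everything except the last two identities.

These are the congruence relations for partial Frobenius (see \cite{Wed} and \cite[Appendix]{Nek}); we recall the argument. Since $A[w^\infty]$ has dimension one, each $T_{w,i}$ extends to a finite flat correspondence. Its reduction can therefore be computed over the dense open set where $A[w^\infty]$ is ordinary. Sorting subgroups according to whether they contain the kernel of Frobenius gives $T_{w,i}=\Phi_wT'_{i-1}+q^iT'_i$, where $T'_i$ is defined by the \'etale subgroups of order $q^i$. Hence
\[ Q_w(X)=(X-\Phi_w)\sum_i(-1)^iq^{i(i+1)/2}T'_iX^{N-1-i}. \qedhere \]
\end{proof}

\subsection{Residues}
Let $k\geq1$, and let $w$ be a suitable place with $q\equiv1\bmod p^M$. Choose a generator $g$ of $\bF_q^\times$. Let $\alpha\in H^1(\bF_q^\times,\bZ/p^M)$ send $g$ to $1$, and let $\beta\in H^2(\bF_q^\times,\bZ/p^M)$ be the class of the extension $\bZ/p^M(q-1)\to\bF_q^\times$, $1\mapsto g$. We pull these classes back to $Y$ using $Y_1$, and define
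\[ \Theta=f_{1,*}\circ(\alpha\cup\beta^k)\circ f_2^*:R\Gamma(\overline X,\cV_M)\to R\Gamma(\overline X,\cV_M)[2k+1]. \]
This is a morphism in the derived category of $\cO/p^M[G_F]$-modules. Let $\zeta\in\mu_{p^M}(\overline F)$ be congruent to $g^{(q-1)/p^M}$ modulo $w$, and let $z=\zeta^{\otimes(-k-1)}$, a basis of $\bZ/p^M(-k-1)$.

Let $x$ be a place of $\overline F$ above $q$, and let $\cX$ be the model of $X$ over the ring of integers of $F_x^{\mathrm{ur}}$. Then $H^*(\cX,\cV_M)=H^*(\overline X,\cV_M)$. For classes on the generic fibre of $\cX$, we write $\equiv$ for equality modulo classes which extend to $\cX$. We write $(q)\in H^1(F_x^{\mathrm{ur}},\mu_{p^M})$ for the Kummer class of $q$.

\begin{lemma}\label{lem:res}
For $y\in H^*(\cX,\cV_M)$ we have $\Theta y\equiv\pm(q)\cup R_x(y)\otimes z$. The sign depends only on conventions, and $R_x$ is as follows.
\begin{enumerate}
\item $R_w=L_1^k\Phi_w$ and $R_{cw}=L_1^k\Phi_{cw}^{-1}$.
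\item If $x$ lies above $w^\varsigma$ or $w^{\varsigma c}$, then $R_x$ is a scalar multiple of $L_2^k(\Phi'_x)^{\pm1}$.
\item If $x$ lies above none of $w,w^c,w^\varsigma,w^{\varsigma c}$, then $R_x=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cY$ be the model of $Y$ which classifies finite flat subgroups $\cG$. In case (3), either $A[w]$ and $A_0[u]$ are both \'etale, or their duals are. So $f_1$, $f_2$ and $Y_1$ extend to finite \'etale maps, and $\Theta y$ extends to $\cX$.

Let $x=w$. The local model of $\cY$ is the product of $\mathbf P^{N-1}$ with the blow-up of $\mathbf P^{N-1}$ in a point of its special fibre. So $\cY$ is regular and flat over the base. A one-dimensional $q$-divisible group over an algebraically closed field has finitely many subgroups of each order. Hence $f_1$ and $f_2$ are finite, and therefore flat, and the trace $f_{1,*}$ is defined over $\cX$.

By \cite{OT} there are a line bundle $\cN$ on $\cY$ and a section $a$ of $\cN^{q-1}$ such that $\cG=\{t\in\cN: t^q=at\}$. The divisor $\cD$ of $a$ lies in the special fibre, and is the locus where $\cG$ is the kernel of Frobenius. Thus $f_1$ maps $\cD$ isomorphically to the special fibre of $\cX$. On $\cD$ we have $f_2=\Phi_w\circ f_1$ and $c_1(\cN)=f_1^*L_1$. The group $A_0[u]$ is constant, so $Y_1$ is the torsor $t^{q-1}=a$. It follows that $\alpha\otimes\zeta$ is the Kummer class $(a)\in H^1(\cY-\cD,\mu_{p^M})$, and that $\beta\otimes\zeta=c_1(\cN)$, up to conventional signs.

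We claim that if $y_1$ is a class on $\cY$, $y_2$ is a class on $\cX$, and $y_1=f_1^*y_2$ on $\cD$, then
\begin{equation}\label{eq:claim}
f_{1,*}\bigl((a)\cup y_1\bigr)\equiv(q)\cup y_2 .
\end{equation}
Indeed, $y_1-f_1^*y_2$ comes from the cohomology of the extension by zero from $\cY-\cD$. Its product with $(a)$ therefore extends to $\cY$, and the trace of this product extends to $\cX$. On the other hand, $f_{1,*}((a)\cup f_1^*y_2)=f_{1,*}(a)\cup y_2$. The class $f_{1,*}(a)$ is the Kummer class of the norm of $a$, whose divisor is $\deg(f_1|_\cD)$ times the special fibre. This proves \eqref{eq:claim}, using only that $\deg(f_1|_\cD)\equiv1\bmod p^M$. Taking $y_1=c_1(\cN)^k\cup f_2^*y$ gives $R_w=L_1^k\Phi_w$.

For $x=cw$ we apply the same discussion to $Y_{w^c}$, using \eqref{eq:transpose}. Now $f_2|_\cD$ is an isomorphism, and $f_1=\Phi_{cw}\circ f_2$ on $\cD$. So $\deg(f_1|_\cD)$ is a power of $q$, and \eqref{eq:claim} still holds. Since $q\equiv 1\bmod p^M$, we have on $\cD$
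\[ c_1(\cN)^k\cup f_2^*y=f_2^*(L_1^ky)=f_1^*(L_1^k\Phi_{cw}^{-1}y). \]
Two signs appear. Inverting the torsor multiplies $\alpha\cup\beta^k$ by $(-1)^{k+1}$. The root of unity congruent to $g^{(q-1)/p^M}$ modulo $cw$ is $\zeta^{-1}$, and this multiplies $z$ by $(-1)^{k+1}$. The signs cancel, which proves (1). Part (2) is the same calculation with $L_2$ and $\Phi'$.
\end{proof}

\subsection{The reciprocity law}
We fix a basis of $\bZ_p(1)$.

\begin{thm}\label{thm:rec}
Let $k\geq1$. Let $P\subset H^i(\overline X,\cV)[1/p]$ be a subspace stable under $G_F$ and under $\Phi_w,\Phi'_w$ for all suitable $w$. Suppose that there is a $G_F$-equivariant map
\[ \mathrm{pr}:H^{i+2k}(\overline X,\cV)[1/p](k)\to P \]
such that $\mathrm{pr}\circ L_1^k=1$ and $\mathrm{pr}\circ L_2^k=0$ on $P$. Let $\xi:G_F\to\End(P)(k+1)$ be a continuous cocycle, unramified almost everywhere, whose class is locally trivial away from $p$ and lies in $H^1_e$ above $p$. Let $w_j$ be suitable places whose residue characteristics $q_j$ tend to $1$ in $\bZ_p$. Then
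\[ \tr\bigl(\xi(\Frob_{w_j})\Phi_{w_j}\bigr)+\tr\bigl(\xi(\Frob_{cw_j})\Phi_{cw_j}^{-1}\bigr)\longrightarrow0 . \]
\end{thm}

\begin{proof}
Write $H^i_M=H^i(\overline X,\cV_M)$. Choose $e$ such that $p^e$ kills the torsion in $H^*(\overline X,\cV)$, and kills every $G_F$-homomorphism $H^l_M\to H^{l'}_M$ with $l\neq l'$, for all $M$. This is possible because the characteristic polynomials of a Frobenius element in different degrees are coprime.

Fix $w=w_j$, and let $M=M_j$ be the valuation of $q_j-1$. The morphism $p^e\Theta$ is zero on cohomology. Its cone therefore gives an extension of $\cO/p^M[G_F]$-modules
\begin{equation}\label{eq:ext}
0\to H_M^{i+2k}\to\mathcal E\to H^i_M\to0 .
\end{equation}
It is unramified outside $\Sigma$ and $q$. Let $I_x$ be the inertia group at a place $x\mid q$. By the definition of the cone, the connecting map $H^i_M\to H^1(I_x,H_M^{i+2k})$ of \eqref{eq:ext} sends $y$ to the geometrically trivial class $\pm p^e\Theta y$. By Lemma \ref{lem:res}, this is $\pm p^e(q)\cup R_x(y)\otimes z$.

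Let $P^\circ$ be the intersection of $P$ with the image of $H^i(\overline X,\cV)$. A fixed $p$-power multiple of the inclusion lifts canonically to a map $P^\circ\to H^i(\overline X,\cV)$. A fixed $p$-power multiple of $\mathrm{pr}$ induces maps $H_M^{i+2k}\to P^\circ(-k)/p^M$ for all $M$. Pulling back and pushing out \eqref{eq:ext} along these maps gives a class
\[ \kappa_j\in H^1\bigl(F,\End(P^\circ)(-k)/p^M\bigr). \]
There is an integer $e'$, independent of $j$, such that the restrictions of $\kappa_j$ to $I_w$ and $I_{cw}$ are
\[ \pm p^{e'}(q)\cup\Phi_w\otimes z\qquad\text{and}\qquad\pm p^{e'}(q)\cup\Phi_{cw}^{-1}\otimes z, \]
with the same sign. At the other places of $F$ above $q$ the class is unramified, because $\mathrm{pr}\circ L_2^k=0$ on $P$.

We may enlarge $\Sigma$ and scale $\xi$ so that $\xi$ is integral, unramified outside $\Sigma$, and locally trivial as an integral class above $\Sigma-\{p\}$. We now use the relation $\sum_v\inv_v(\kappa_j\cup\xi)=0$. Only $w$, $w^c$ and the $p$-adic places contribute. At a $p$-adic place, the extension $\kappa_j$ is a subquotient of $\mathcal E\oplus P^\circ/p^M\oplus P^\circ(-k)/p^M$. By Proposition \ref{prop:ss} it lies in a category $\cS^{[a,b]}$ independent of $j$. So its contribution tends to $0$, by Lemma \ref{lem:limit}. At $w$ and $w^c$, the local pairing with the unramified class $\xi$ is the trace pairing of the residue with $\xi(\Frob)$. The sum of these two contributions is the expression in the theorem multiplied by $p^{e'}$ and by a unit.
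\end{proof}

\section{Partial Frobenius and Galois representations}\label{sec:partial}

Let $H(U,\lambda)$ be the space of $Z(\bA^\infty)$-invariants in $H^*(\overline X_U,\cV_\lambda)\otimes_\cO\Qpbar$. By Matsushima's formula it is a direct sum of \emph{eigenspaces}, on each of which almost all unramified Hecke algebras of $G$ act by given characters.

Suppose that $\lambda$ is strictly dominant, and let $H\subset H(U,\lambda)$ be an eigenspace. Only discrete series contribute to $H$. By \cite[Corollaire 5.3]{Lab} and \cite[Theorem 2.1.1]{BLGGT}, there is a semisimple representation $\rho=\rho_H:G_F\to\GL_N(\Qpbar)$ with the following properties. It satisfies $\rho^c\cong\rho^\vee\otimes\epsilon^{1-N}$. It is compatible with the local Langlands correspondence at the split places away from $p$, up to semisimplification. It is de Rham, with Hodge--Tate weights $h_{\tau,i}=\lambda_{\tau,i}+N-i$. We normalize base change and the labelling of weights so that
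\[ \det(X-\rho(\Frob_w))=Q_w(X)\ \text{ on }H. \]
Let $\rho^\varsigma$ be the conjugate of $\rho$ by a lift of $\varsigma$, and let $R_H=\rho\otimes\rho^\varsigma$.

\subsection{Generic weights}
Fix one embedding $\tau$. We call $\lambda$ \emph{generic} if it is strictly dominant and the $2N$ integers $h_{\tau,i},h_{\tau\varsigma,i}$ satisfy no non-trivial linear relation with integer coefficients of absolute value at most $C$. Here $C\geq N$ is a constant depending only on $N$, chosen in the next proof.

\begin{lemma}\label{lem:mono}
Let $H$ be an eigenspace of generic weight, and let $\bJ$ be the Zariski closure of the image of $\rho\oplus\rho^\varsigma$.
\begin{enumerate}
\item There is a Levi subgroup $\bL\subset\GL_N$ such that $\bL\times\bL$ is normalized by $\bJ$, contains $\bJ^\circ$, and has the same derived group as $\bJ^\circ$. A maximal torus of $\bJ^\circ$ has $N^2$ distinct weights on $R_H$.
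\item Every non-empty open subset of $\Gamma_\infty$ contains an element $s$ such that $\rho(s)$ has distinct eigenvalues.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite{Sen}, the group $\bJ^\circ$ has a cocharacter with weights $h_{\tau,i},h_{\tau\varsigma,i}$. So its weights on $\rho\oplus\rho^\varsigma$ and on $R_H$ are distinct. Its centralizer in $\GL_{2N}$ is then the torus $\mathbf S$ which acts by scalars on each of its irreducible summands. The group $\bJ^\circ\mathbf S$ is determined up to conjugacy by its derived group, so it lies in one of finitely many conjugacy classes. If its rank is less than $2N$, the weights of its maximal torus satisfy a relation with coefficients bounded in terms of $N$. We choose $C$ to exclude this. Then $\bJ^\circ\mathbf S$ is a Levi subgroup. It has the form $\bL\times\bL$ because $\rho$ and $\rho^\varsigma$ have the same image. This proves (1).

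For (2), take $\bL$ to be block diagonal. The Zariski closure of $\rho(\Gamma_\infty)$ contains the derived group of $\bL$. So each of its components contains a monomial matrix $m$. Let $\mathbf T$ be the diagonal torus of its identity component. For $t\in\mathbf T$, the characteristic polynomial of $mt$ has the form
\[ \prod_O\Bigl(X^{|O|}-c_O\prod_{i\in O}t_i\Bigr), \]
where $O$ runs over the cycles of $m$. It is therefore enough to show that for disjoint $O,O'$ the character $\chi=\prod_{i\in O}t_i^{|O'|}\prod_{i\in O'}t_i^{-|O|}$ is non-trivial on $\mathbf T$. If it is trivial, it extends to $\bL$, and $\chi\circ\rho$ factors through $\epsilon$ on an open subgroup of $G_F$. Its Hodge--Tate weights at embeddings above $\tau$ and $\tau\varsigma$ are then equal, contrary to genericity.
\end{proof}

We call an eigenspace $H$ \emph{good} if its weight is generic and $\rho(\Gamma_\infty)\subset\bL$. In this case the inverse image $\Gamma_H\subset G_F$ of $\bL\times\bL$ is an open subgroup containing $\Gamma_\infty$. Every component of $\bJ\cap(\bL\times\bL)$ contains a central element of $\bL\times\bL$. Hence the elements which have distinct eigenvalues on $R_H$ form a dense open subset $\Gamma_H^{\mathrm{reg}}$ of $\Gamma_H$.

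\begin{lemma}\label{lem:good}
Let $H$ be good. The action of $\Gamma_H$ on the semisimplification $H^{\mathrm{ss}}$ comes from an algebraic action of $\bL\times\bL$ with the following property. If $w$ is suitable and $\Frob_w\in\Gamma_H^{\mathrm{reg}}$, then $\Phi_w$ and $\Phi'_w$ act on $H$ as polynomials in $\Frob_w$, and they act on $H^{\mathrm{ss}}$ as $(\rho(\Frob_w),1)$ and $(1,\rho^\varsigma(\Frob_w))$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:ES} and the Chebotarev density theorem, each $\gamma\in G_F$ satisfies on $H$ the characteristic polynomial of $R_H(\gamma)$. This identity extends to the Zariski closure of $G_F$ in $\GL(H^{\mathrm{ss}})\times\bJ$. The kernel of the projection from this closure to $\bJ$ is normal and acts unipotently on $H^{\mathrm{ss}}$, so it is trivial. Thus $H^{\mathrm{ss}}$ is a representation of $\bJ$.

Let $\bJ'=\bJ\cap(\bL\times\bL)$, and let $\mathbf D$ be its diagonal subgroup. A character of $\mathbf D$ which occurs in $H^{\mathrm{ss}}$ agrees on each component of $\mathbf D$ with a weight of $R_H$. These weights are distinct on $\mathbf D^\circ$, so the same weight serves for every component. The constituents of $R_H$ are minuscule, so a dominant weight of $R_H$ is the highest weight of a constituent. It follows that $H^{\mathrm{ss}}|_{\bJ'}$ is a sum of constituents of $R_H|_{\bJ'}$. These are representations of $\bL\times\bL$, which gives the action.

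Let $a_i$ and $b_l$ be the roots of $Q_w$ and $Q_{w^\varsigma}$. The products $a_ib_l$ are distinct, so there is a polynomial $\varphi$ with $\varphi(a_ib_l)=a_i$ for all $i,l$. Lemma \ref{lem:ES} gives $\Phi_w=\varphi(\Frob_w)$ on $H$, and $\varphi(\Frob_w)$ acts on $R_H$ as $\rho(\Frob_w)\otimes1$. The argument for $\Phi'_w$ is the same.
\end{proof}

\subsection{Congruences}
There are countably many good eigenspaces, as the level and the weight vary. An \emph{admissible sequence with limit $s\in\Gamma_\infty$} is a sequence $\bw=(w_j)$ of places of $\overline F$ such that:
\begin{itemize}
\item $F_{w_j}=\bQ_{q_j}$, where the primes $q_j$ tend to infinity;
\item $\Frob_{w_j}\to s$ in $G_F$;
\item for each good $H$, we have $\Frob_{w_j}\in\Gamma_H^{\mathrm{reg}}$ for all large $j$.
\end{itemize}
By the Chebotarev density theorem, every $s\in\Gamma_\infty$ is such a limit. If $\bw$ is admissible and $\gamma\in G_{F^+}$, then $\gamma\bw$ is admissible with limit $\gamma s\gamma^{-1}$.

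Let $\cB$ be the free associative $\cO$-algebra on symbols $\gamma\in G_F$ and $\Phi_\bw,\Phi'_\bw,T_\bw$, where $\bw$ is admissible. Given $B\in\cB$, substitute $\Phi_{w_j},\Phi'_{w_j},T_{w_j,1}$ for the latter symbols. At any given level this defines, for large $j$, an operator $B_j$ on cohomology. By Lemma \ref{lem:good}, the operators $B_j$ converge on $H^{\mathrm{ss}}$ for each good $H$. If $\bw$ has limit $s$, then the limits of $\Phi_\bw$, $\Phi'_\bw$, $T_\bw$ are
\begin{equation}\label{eq:limits}
(\rho(s),1),\qquad(1,\rho^\varsigma(s)),\qquad\tr\rho(s).
\end{equation}
Let $\cI\subset\cB$ be the two-sided ideal of elements whose limit is zero for every good $H$.

\begin{prop}\label{prop:cont}
Let $B\in\cI$. Then $\tr(B_j\mid H)\to0$ for every eigenspace $H$, of any level and weight.
\end{prop}

\begin{proof}
We use non-commutative traces \cite[Rapport, \S4]{SGA}. For a Galois covering in the tower of Shimura varieties, with group $\Delta$, the cohomology complex is perfect over the group ring of $\Delta$. For large $j$, the operator $B_j$ acts on it, as does any fixed Hecke operator which commutes with $\Delta$. The product of these operators has a trace in the cocentre of the group ring. Its trace on the cohomology of the local system attached to a representation of $\Delta$ is obtained by applying the character of that representation.

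Let $H\subset H(U,\lambda)$. Choose an integral operator $T$ which is a non-zero scalar on $H$ and zero on the other eigenspaces. We take $T$ to be the product of an unramified Hecke operator with the sum over the finite group through which $Z(\bA^\infty)$ acts.

\emph{First suppose that $\lambda$ is generic.} Let $F_1$ be the compositum of the Galois extensions of $F$ of degree at most $N!$ which are unramified outside $\Sigma$. It is a finite extension. By Lemma \ref{lem:mono}(2), there are $s_1,\dots,s_l\in\Gamma_\infty$ which exhaust the image of $\Gamma_\infty$ in $\Gal(F_1/F)$, and such that each $\rho_H(s_i)$ has distinct eigenvalues.

Let $M$ be large. Choose suitable places $v_1,\dots,v_l$, of distinct residue characteristics and not involved in $T$, such that $\Frob_{v_i}$ and $s_i$ agree on $F_1(\zeta_{p^M})$ and on $\rho_H$ modulo $p^M$. Let $U_0\subset U$ be Iwahori at these places. Let $U_1\subset U_0$ be the subgroup with quotient $\Delta_M=(\bZ/p^M)^{Nl}$ obtained from the diagonal entries, and let $\delta_{i,a}$ be the standard generators of $\Delta_M$. Put
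\[ D=\prod_i\prod_{a\neq b}(t_{i,a}-q_{v_i}t_{i,b}),\qquad \mathfrak d=\prod_i\prod_{a<b}\bigl(\delta_{i,a}^{N!}-\delta_{i,b}^{N!}\bigr). \]
Here the $t_{i,a}$ are the usual commuting Hecke operators of level $U_1$ attached to a uniformizer at $v_i$ (see \cite[Proposition 2.2.7]{ACC}). Let $\theta_j\in\cO[\Delta_M]$ be the trace of $B_jTD$ on $R\Gamma(\overline X_{U_1},\cV_\lambda)$.

Let $\chi$ be a character of $\Delta_M$ with $\chi(\mathfrak d)\neq0$. We claim that every eigenspace $H'\subset H(U_1,\lambda)$ with non-zero $\chi$-part is good. Let $\bL'$ be its Levi subgroup. It has index dividing $N!$ in its normalizer. By local--global compatibility, there is an element $t$ of the inertia group at $v_i$ such that $\rho_{H'}(t)^{N!}$ has distinct eigenvalues, and $\rho_{H'}|_{G_{F_{v_i}}}$ is a sum of characters. The element $\rho_{H'}(t)^{N!}$ lies in $\bL'$, and hence so does its centralizer. Thus $\rho_{H'}(G_{F_{v_i}})\subset\bL'$, and the same holds at $v_i^c$. The fixed field of $\rho_{H'}^{-1}(\bL')$ is therefore split at all these places, so it is contained in $F_1$. By the choice of the $s_i$, it is fixed by $\Gamma_\infty$. This proves the claim.

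For large $j$, the operator $B_j$ acts on a good eigenspace through $\Qpbar[G_F]$, and tends to zero on each irreducible constituent. So the claim shows that $\chi(\theta_j)\to0$. Hence every limit point of $(\theta_j)$ is killed by $\mathfrak d$.

The augmentation of $\theta_j$ is the trace of $B_jTD$ at level $U_0$. There $D$ is central. It kills the Iwahori invariants of every irreducible representation other than the irreducible unramified principal series, and these have $N!$ Iwahori invariants and one spherical vector. So the augmentation is $b_M\tr(B_j\mid H)$, where $b_M$ is $(N!)^l$ times the eigenvalue of $TD$ on $H$. By the choice of the $s_i$, the valuation of $b_M$ is bounded as $M\to\infty$.

Let $\ell$ be a limit point of $\tr(B_j\mid H)$. For each large $M$ we have found an element of $\cO[\Delta_M]$ which is killed by $\mathfrak d$ and has augmentation $b_M\ell$. Lift these elements to the compact integral domain $\cO[[\bZ_p^{Nl}]]$. Every limit point of the lifts is killed by $\mathfrak d$, so is zero. Thus $b_M\ell\to0$, and $\ell=0$.

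\emph{Now let $\lambda$ be arbitrary}, and let $M\geq1$. Choose a generic weight $\lambda'$ which is congruent to $\lambda$ modulo the order of $\GL_N(\cO/p^M)$. The characters of the two algebraic representations are then congruent modulo $p^M$ on $U_p$. To see this, twist both by a power of the determinant so that they are polynomial. The Jacobi--Trudi formula writes the character as $\det(\mathsf h_{\lambda_a-a+b})$, where $\mathsf h_i$ is the complete symmetric function. For $i\geq1-N$, the value $\mathsf h_i(g)$ is a fixed matrix coefficient of the $i$th power of the companion matrix of $g$, which gives the congruence.

Applying the first paragraph to a covering which trivializes both sheaves modulo $p^M$, we obtain
\[ \tr\bigl(B_jT\mid H(U,\lambda)\bigr)\equiv\tr\bigl(B_jT\mid H(U,\lambda')\bigr)\pmod{p^M} \]
for large $j$. The right side tends to zero by the generic case. The left side is a fixed non-zero multiple of $\tr(B_j\mid H)$, and $M$ was arbitrary.
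\end{proof}

\subsection{Speh representations}\label{sec:speh}
Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\bA_F)$ of unitary type. Let $1\leq k<g(\pi)$, $m=k+1$ and $N=nm$. Choose a conjugate self-dual Hecke character $\mu$ whose restriction to $\bA_{F^+}^\times$ is $\delta^{(n-1)(m-1)}$. Let $\Pi$ be the discrete automorphic representation of $\GL_N(\bA_F)$ with cuspidal support $\pi\otimes\mu|\cdot|^{k/2-i}$, $0\leq i\leq k$. It is conjugate self-dual of sign $(-1)^{N-1}$, and it is regular algebraic because $m\leq g(\pi)$. Its Galois representation is $\bigoplus_{i=0}^kr'(-i)$. Here $r'$ is the twist of $r_{\pi,\iota}$ by a character $\psi$ such that $\psi\psi^c$ is a power of $\epsilon$.

We assume that $\pi\otimes\mu$ is unramified at the inert places and has Iwahori-fixed vectors above $p$.

\begin{prop}\label{prop:speh}
There are an eigenspace $H\subset H(U,\lambda)$, for some $U$ and $\lambda$, and a subspace $P\subset H$ of dimension $n^2$, with the following properties.
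\begin{enumerate}
\item On $H$, $Q_w$ is the characteristic polynomial of $\Frob_w$ on $\bigoplus_{i=0}^kr'(-i)$.
\item The lowest degree part of $H$ is a sum of copies of $P$, as a module for $G_F$ and the operators $\Phi_w,\Phi'_w$.
\item $P$ satisfies the hypotheses of Theorem \ref{thm:rec}.
\end{enumerate}
\end{prop}

\begin{proof}
The Arthur parameter defined by $\Pi$ is simple. So every member of its global packet for $G$ is automorphic with multiplicity one, and these are the only automorphic representations with its Hecke eigenvalues. For the quasi-split group this is \cite[Theorem 2.5.2]{Mok}. For the pure inner form $G$ it follows from the stable multiplicity formula \cite[Theorem 5.1.2]{Mok}, as explained in \cite[\S2.3]{MR}. The local packets at split places are singletons, and each packet at an inert place has one member with a $U_v$-fixed vector. Let $\sigma$ be the resulting representation of $G(\bA_{F^+}^\infty)$. Choose a level with $\sigma^U\neq0$, and let $H$ be the eigenspace of $\sigma$. Then (1) holds.

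The real packets are those of Adams and Johnson \cite{AMR}. At a definite place there is one member. At each of the two indefinite places there are $n$ members, all cohomologically induced from Levi subgroups isomorphic to $U(1,m-1)\times U(m)^{n-1}$. The relative Lie algebra cohomology of each is that of $\mathbf P^{m-1}$, shifted to begin in degree $N-m$. By hard Lefschetz it is generated by its lowest class under the K\"ahler class of that place, which is a non-zero multiple of $L_1$ or $L_2$. Matsushima's formula now gives
\[ H=\sigma^U\otimes P\otimes\Qpbar[L_1,L_2]/(L_1^m,L_2^m), \]
where $P$, the multiplicity space of $\sigma$ in degree $2(N-m)$, has dimension $n^2$.

The group $G_F$ and the operators $\Phi_w,\Phi'_w$ commute with the Hecke algebras at the places above $\Sigma$. These algebras act irreducibly on $\sigma^U$, so $G_F$, $\Phi_w$ and $\Phi'_w$ act in lowest degree through $P$. Embed $P$ in $H$ using a non-zero vector of $\sigma^U$. The summands $\sigma^U\otimes P\otimes L_1^aL_2^b$ are Galois stable, and projection to the summand with $(a,b)=(k,0)$ gives the map $\mathrm{pr}$.
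\end{proof}

\begin{thm}\label{thm:plectic}
Suppose that $r'|_{\Gamma_\infty}$ is absolutely irreducible. Then there is a $G_F$-equivariant homomorphism of unital algebras $\Psi:\ad r'\to\End(P)$ such that, for every admissible sequence $\bw$ with limit $s$,
\[ \Phi_{w_j}|_P\longrightarrow\Psi(r'(s)). \]
\end{thm}

\begin{proof}
The operators $B_j$ preserve a lattice in $P$. Taking limits along a fixed non-principal ultrafilter gives a homomorphism $\cB\to\End(P)$. It sends $T_\bw$ to the scalar $m\tr r'(s)$. By purity, a polynomial in a Frobenius element projects $H$ onto its lowest degree. Since $\cI$ is an ideal, Proposition \ref{prop:cont} shows that every element of $\cI$ has trace zero on $P$.

Let $\cC\subset\End(P)$ be the $E$-algebra generated by the images of all $\Phi_\bw$ and $\Phi'_\bw$, and let $\overline{\cC}$ be its quotient by its radical. If an element of $\cI$ maps into $\cC$, its image is orthogonal to $\cC$ under the trace form, and so vanishes in $\overline{\cC}$. By \eqref{eq:limits}, the images of $\Phi_\bw$ and $\Phi'_\bw$ in $\overline{\cC}$ therefore depend only on $s$. For the same reason they define algebra homomorphisms
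\[ \phi,\phi':E[\Gamma_\infty]\to\overline{\cC} \]
whose images commute.

The full polarization of the Cayley--Hamilton identity for $N\times N$ matrices has integer coefficients. Substituting symbols $\Phi_\bw$ for the products of matrices in it, and symbols $T_\bw$ for their traces, gives elements of $\cI$. So $\phi$ satisfies this identity with respect to the trace function $m\tr r'$. Let $x\in E[\Gamma_\infty]$ satisfy $r'(x)=0$. All the traces $\tr r'(x^i)$ vanish, and the identity gives $\phi(x)^N=0$. Thus $\phi(\ker r')$ is a nilpotent ideal in the image of $\phi$. It commutes with the image of $\phi'$, so it generates a nilpotent ideal of $\overline{\cC}$, and it is zero.

By irreducibility, $\phi$ factors through $r':E[\Gamma_\infty]\twoheadrightarrow M_n(E)$. In the same way $\phi'$ factors through $(r')^\varsigma$. (Here the traces are represented by the sequences $\varsigma\bw$, which are admissible because $R_H^\varsigma\cong R_H$.) Hence $\overline{\cC}$ is a non-zero quotient of $M_n(E)\otimes M_n(E)$, and has dimension $n^4=\dim\End(P)$. It follows that $\overline{\cC}=\cC=\End(P)$.

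Define $\Psi$ by $\phi=\Psi\circ r'$. It is equivariant because $\gamma\Phi_w\gamma^{-1}=\Phi_{\gamma w}$. Every subsequence of an admissible sequence is admissible, so the limit along the ultrafilter is an ordinary limit.
\end{proof}

\section{Applications}\label{sec:app}

We use repeatedly that restriction to a finite extension is injective on Selmer groups with coefficients in $E$.

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $r=r_{\pi,\iota}$. By Lemma \ref{lem:crit}, the character $\eta\delta^k$ cuts out a totally real cyclic extension of $F^+$. After base change to it, we may assume that $\eta=\delta^k$ and that $r|_{\Gamma_\infty}$ is irreducible. Neither $W$ nor $W^\vee(1)$ has invariants, so their Selmer groups have the same dimension. If $k=0$, the result is \cite[Theorem A]{Tho}. We may therefore assume that $k\geq1$ and $W=\ad r\otimes\delta^k\epsilon^{k+1}$.

Choose $\mu$ as in \S\ref{sec:speh}. By \cite[Lemma 5.1]{NT}, there is a finite set of places such that $r(\Gamma_\infty)$ is unchanged in any extension in which they split. Subject to this splitting condition, we make two soluble base changes. After the first, $\pi\otimes\mu$ has Iwahori-fixed vectors above $p$. For the second, we adjoin three imaginary quadratic fields, linearly disjoint from $F$ and from each other. We choose them so that $p$ and the primes below the ramified places of $F$ and of $\pi\otimes\mu$ split in all three, and so that each prime which ramifies in one of them splits in another. Take $F_0$ to be the first of these fields, and let $\varsigma$ act non-trivially only on the second. All the assumptions of \S\ref{sec:setup} and \S\ref{sec:speh} now hold.

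Let $\xi$ be a cocycle representing a class in $H^1_f(F^+,W)$. Let $P$ and $\Psi$ be as in Proposition \ref{prop:speh} and Theorem \ref{thm:plectic}, and note that $\ad r'=\ad r$. By Lemma \ref{lem:local}, Theorem \ref{thm:rec} applies to $\Psi\circ\xi|_{G_F}$. Let $s\in\Gamma_\infty$, and let $\bw$ be an admissible sequence with limit $s$. Then $q_j\to1$ in $\bZ_p$, and $c\bw$ is admissible with limit $s^c$. Since $\tr\circ\Psi=n\tr$, we obtain
\begin{equation}\label{eq:final}
\tr\bigl(\xi(s)r'(s)\bigr)+\tr\bigl(\xi(s^c)r'(s^c)^{-1}\bigr)=0 .
\end{equation}

The element $c$ acts on $W$ by $X\mapsto(-1)^k(-1)^{k+1}(-X^*)=X^*$. The cocycle relation therefore gives
\[ \xi(s^c)=\xi(s)^*+(1-s^c)\xi(c). \]
The last term has trace zero against $r'(s^c)^{-1}$, and $r'(s^c)^{-1}=r'(s)^*$ by \eqref{eq:pol}. So the two terms of \eqref{eq:final} are equal, and $\tr(\xi(s)r'(s))=0$ for all $s\in\Gamma_\infty$.

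This says that the representation $(1+\varepsilon\xi)r'$ of $\Gamma_\infty$ over $E[\varepsilon]/(\varepsilon^2)$ has the same trace as $r'$. A deformation of an absolutely irreducible representation is determined by its trace, so $\xi|_{\Gamma_\infty}$ is a coboundary. Hence the class of $\xi|_{G_F}$ is inflated from $H^1(\Gal(F(\zeta_{p^\infty})/F),E(k+1))$, which is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Put $M_i=\Sym^{2i}r\otimes(\det r)^{-i}$. Choose a CM quadratic extension $K/F$, with character $\delta$. The representation $\vartheta\otimes\delta^{b+k+1}$ cuts out a totally real field. Passing to this field, we may assume that $\vartheta=\delta^{b+k+1}$. By \cite[Theorem 5.4.1]{BLGGT}, we may assume after a further totally real extension that $\Sym^br$ is automorphic. A twist of its base change to $K$ is then a representation $\pi$ of unitary type with $g(\pi)=\kappa_0-1$.

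The Zariski closure of $r(G_{K(\zeta_{p^\infty})})$ contains $\mathrm{SL}_2$ (see \cite[\S2.5]{NT}), so Theorem \ref{thmA} applies to $\pi$ with $\eta=\delta^k$. Over $K$ we have $\ad r_{\pi,\iota}\cong\bigoplus_{i=0}^bM_i$. Complex conjugation has trace $-(b+1)$ on $\ad r_{\pi,\iota}$ and trace $(-1)^i$ on $M_i$. So over $F$ we have
\[ \ad r_{\pi,\iota}\cong\bigoplus_{i=0}^bM_i\otimes\delta^{i+1}. \]
Thus $M_b\otimes\vartheta\otimes\epsilon^j$ is a direct summand of $\ad r_{\pi,\iota}\otimes\delta^k\epsilon^j$, whose Selmer group vanishes.
\end{proof}

\end{document}
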